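\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{lemma}[theorem]{\sc Lemma}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}

\title[The sextic double fourfold]
{Mori structures on a four-dimensional Fano variety of index 2 and degree 2.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be the double cover of $\PP^4$ branched over a general sextic. We show that
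every Mori fibre space birational to $X$ is either $X$ or the blow-up of the base
surface of a pencil of hyperplane sections, fibred over $\PP^1$. Consequently
$\Bir(X)=\Aut(X)\cong\ZZ/2$, and $X$ is birational neither to a conic bundle nor to a
fibration in del Pezzo surfaces. This settles the four-dimensional case left open by
Pukhlikov's theorem on double spaces of index two.
\end{abstract}

\maketitle

\section{Preliminaries.}
\label{sec1}

We work over $\CC$. Let $W=\{f=0\}\subset\PP^4$ be a non-singular sextic, and let
$$
\sigma\colon X=\{w^2=f(x_0,\dots,x_4)\}\longrightarrow\PP^4
$$
be the double cover branched over $W$. Put $H=\sigma^*\OO(1)$. Then
$$
\Pic(X)=\ZZ H,\qquad K_X=-2H,\qquad H^4=2 .
$$
Degrees of cycles on $X$ are taken with respect to $H$. A \emph{line} on $X$ is a curve
of degree 1. A \emph{hyperplane section} is the preimage of a hyperplane, and a
\emph{plane section} is the preimage of a plane.

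Each plane section $B$ is the base surface of a pencil of hyperplane sections. Thus the
blow-up $\varphi_B\colon X_B\to X$ of $B$ carries a fibration $\rho_B\colon X_B\to\PP^1$
in sextic double solids. Recall that a \emph{Mori fibre space} is an extremal
$K$-negative contraction $V\to T$, with $\dim T<\dim V$, of a projective variety $V$
having $\QQ$-factorial terminal singularities.

In section \ref{sec3} we give four explicit conditions on $f$, and call $X$
\emph{regular} if they hold. They hold on a non-empty Zariski open set of sextics, and
they make every $\rho_B$ a Mori fibre space. Our result says that there are no further
models.

\begin{theorem}
\label{main}
Let $X$ be regular, let $V\to T$ be a Mori fibre space, and let
$\chi\colon X\dasharrow V$ be a birational map. Then either $\chi$ is an isomorphism, or
there is a plane section $B$ such that $\chi\circ\varphi_B\colon X_B\to V$ is an
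isomorphism identifying $\rho_B$ with $V\to T$. In particular:
\begin{itemize}
\item[\rm i)] $\Bir(X)=\Aut(X)$, and this group has order $2$ for general $f$;
\item[\rm ii)] every dominant rational map from $X$ to a variety of positive dimension
whose general fibre is irreducible and uniruled is, up to a birational map of the
target, given by a pencil of hyperplane sections;
\item[\rm iii)] $X$ is not birational to a conic bundle or to a fibration in del Pezzo
surfaces.
\end{itemize}
\end{theorem}

The first description of this kind for a Fano variety of index 2 is due to Grinenko
\cite{Gr}, who treated the three-dimensional double Veronese cone. Pukhlikov \cite{P10}
determined the rationally connected fibrations and the birational automorphisms of
general double spaces of index 2 and dimension at least 5. In dimension 4 he excluded
many types of maximal singularities, but not all. The biregular form of the statement,
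as in theorem \ref{main}, is given in \cite{P21} for dimension at least 8, with some
singularities allowed.

In dimension 4 non-rationality is known by other methods. A very general $X$ is not
stably rational \cite{CTP}, and by a recent theorem of Cai, Harder and Lee \cite{CHL} no
non-singular $X$ is rational. These results do not determine $\Bir(X)$ or the fibrations
on $X$. To our knowledge, theorem \ref{main} gives the first complete list of Mori fibre
spaces for a non-singular Fano fourfold of index greater than 1. We make no claim about
non-regular $X$.

The proof has the same two stages as those in \cite{Gr} and \cite{P10}. First, a mobile
system on $X$ with a maximal singularity must have one along a plane section $B$.
Second, its transform on $X_B$ has no maximal singularities. In the first stage we exclude
points by projecting the self-intersection of the system to $\CC^3$, so that the
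$8n^2$-inequality used in \cite{P10} is not needed. For lines we use the technique of
\cite{Gr}: Kawakita's theorem reduces the question to weighted blow-ups, and the system
is restricted to surfaces through a curve of small degree. In the second stage we show
that every hyperplane section of $X$, singular or not, has global log canonical
threshold 1.

Section \ref{sec2} collects the local tools, and section \ref{sec3} describes the
geometry of $X$ and $X_B$. The first stage occupies section \ref{sec4}, and the second
occupies sections \ref{sec5} and \ref{sec6}. The theorem is deduced in section
\ref{sec7}.

\section{Maximal singularities, weighted blow-ups and projections.}
\label{sec2}

Let $\M$ be a mobile linear system, that is, one without fixed components, and let $n>0$.
An exceptional prime divisor $E$ over the variety, with discrepancy $a(E)$, is a
\emph{maximal singularity} of $\frac1n\M$ if $\ord_E\M>n\,a(E)$. For a valuation
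$v=q\ord_E$ we put $A(v)=q(a(E)+1)$. We abbreviate ``log canonical'' to lc.

We use the following standard facts.
\begin{itemize}
\item If a maximal singularity over a non-singular variety has centre $C$, then
$\mult_C\M>n$. If $C$ has codimension at least 3, then $\mult_C(D_1\cdot D_2)>4n^2$ for
general $D_1,D_2\in\M$. This is the \emph{$4n^2$-inequality} \cite[Chapter 2]{P13}.
\item \emph{Inversion of adjunction} \cite[Theorem 5.50]{KM}. Let $S$ be a normal klt
Cartier divisor on a normal Gorenstein variety $U$, and let $\Delta\ge0$ be a
$\QQ$-Cartier divisor not containing $S$. Then $(U,S)$ is plt near $S$, and
$(U,S+\Delta)$ is lc near $S$ if and only if $(S,\Delta|_S)$ is lc.
\item Convex combinations of lc boundaries are lc, and log canonical thresholds are lower
semicontinuous in families.
\end{itemize}

The next statement combines the existence of extremal extractions
\cite[Proposition 2.10]{Co} with Kawakita's classification of divisorial contractions
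to non-singular points \cite{Ka}; compare \cite[section 2]{Gr}.

\begin{theorem}
\label{kaw}
Let $\M$ be a mobile system on a non-singular threefold germ $(Y,p)$. Suppose that
$(Y,c\M)$ is canonical, is terminal away from $p$, and is not terminal. Then there are
local coordinates at $p$ and coprime integers $1\le a\le b$ such that the exceptional
divisor of the blow-up with weights $(1,a,b)$ is crepant for $(Y,c\M)$, that is,
$c\wt(\M)=a+b$.
\end{theorem}

The idea of projecting the self-intersection to a hypersurface goes back to Pukhlikov
\cite{P02} and to de Fernex, Ein and Musta\c t\u a \cite{dFEM}. The lemma below is a
variant of the codimension 2 case of \cite[Theorem 2.5]{dFM}. Our projection will not be
completely general, so we give a direct proof. Divisorial valuations centred at a
non-singular point, and their discrepancies, depend only on the analytic germ, so we may
work on $\CC^4$.

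\begin{lemma}
\label{res}
Let $v=\ord_E$ have centre $0\in\CC^4$, and let $u$ be its restriction to
$K=\CC(y_1,y_2,y_3)$. Then $u$ is a positive integer multiple of a divisorial valuation
centred at $0\in\CC^3$, and $r=A(v)-A(u)$ is positive. For Weierstrass polynomials
$F_1,F_2\in\CC\{y_1,y_2,y_3\}[y_4]$ we have
$$
v(F_1)\,v(F_2)\le r\cdot u\bigl(\Res(F_1,F_2)\bigr).
$$
\end{lemma}

\begin{proof}
The first assertion is \cite[Lemma 2.3]{dFM}. We may assume that the resultant is
non-zero. Truncating the coefficients of $F_1,F_2$ at a high order does not change the
three values, so we may take the coefficients in $K$.

Put $z=y_4$ and extend $v$ to $\overline K(z)$. The value groups of $\overline K$ and
$\overline K(z)$ both equal $\QQ$, and their residue fields have transcendence degrees 2
and 3. Since rational functions in $z$ split into linear factors, the second residue
field is generated over the first by the residues of elements $t=(z-\alpha)/c$, where
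$\alpha,c\in\overline K$ and $v(t)=0$. Choose such a $t$ with transcendental residue.
Then
\begin{equation}
\label{gauss}
v\Bigl(\sum c_it^i\Bigr)=\min_i v(c_i)\qquad(c_i\in\overline K).
\end{equation}

For a valuation $q\ord_G$ and a rational form $\omega$ of top degree, the number
$q(1+\ord_G\omega)$ is unchanged by finite extensions of the function field, by the
Hurwitz formula. On $K'=K(\alpha,c)$ we have $v=q\ord_G$ for some divisor $G$, and by
\eqref{gauss} we have $v=q\ord_{G\times\mathbb A^1}$ on $K'(t)$. For
$\omega=dy_1\wedge dy_2\wedge dy_3$ we have $\omega\wedge dz=c\,\omega\wedge dt$.
Therefore $A(v)=A(u)+v(c)$, that is, $r=v(c)$.

By \eqref{gauss}, $v(z-\beta)\le r$ for all $\beta\in\overline K$. In particular
$r\ge v(z)>0$. The roots $\alpha_i$ of $F_1$ and $\beta_j$ of $F_2$ have positive values,
so $a_i=v(z-\alpha_i)$ and $b_j=v(z-\beta_j)$ lie in $(0,r]$. Hence
$$
v(\alpha_i-\beta_j)\ge\min(a_i,b_j)\ge a_ib_j/r .
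$$
It remains to sum over $i$ and $j$.
\end{proof}

The last lemma of this section can also be deduced from Cheltsov's inequality \cite{Ch2}.

\begin{lemma}
\label{surf}
Let $Q$ be a non-singular curve through a non-singular point $q$ of a surface, let
$0\le\kappa\le1$, and let $\Omega\ge0$ be a $\QQ$-divisor not containing $Q$. If
$(\Omega\cdot Q)_q\le2\kappa$ and $\mult_q\Omega\le2(1-\kappa)$, then $\kappa Q+\Omega$
is lc at $q$.
\end{lemma}

\begin{proof}
Blow up $q_1=q$. Having obtained the exceptional curve $e_k$, blow up the point $q_{k+1}$
where it meets the transform of $Q$. Let $m_k$ be the multiplicity at $q_k$ of the
transform of $\Omega$. Then $m_k\le\min(2\kappa,2-2\kappa)\le1$, and
$$
s_k=m_1+\dots+m_k\le\min\bigl(2\kappa,\,2k(1-\kappa)\bigr)\le\kappa+k(1-\kappa).
$$
The coefficient of $e_k$ in the log pull-back is $c_k=s_k-k(1-\kappa)\le1$; put $c_0=0$.
We also have $m_k+c_{k-1}=s_k-(k-1)(1-\kappa)\le1$. So at any point of $e_k$ other than
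$q_{k+1}$, the effective part of the remaining boundary meets $e_k$ with multiplicity at
most $m_k+\max(c_{k-1},0)\le1$. By inversion of adjunction the pair is lc there. For large
$k$ the transform of $\Omega$ misses $q_{k+1}$, and the pair is lc at this point too.
\end{proof}

\section{Geometric constructions.}
\label{sec3}

\noindent{\bf The regularity conditions.} We call $X$ \emph{regular} if the following
hold.
\begin{itemize}
\item[(R1)] Every plane section has at most Du Val singularities. In particular, it is
normal and irreducible.
\item[(R2)] Let $p$ be a singular point of a hyperplane section, written as
$w^2=q_2+q_3+\dots$ with $q_i$ homogeneous of degree $i$ in affine coordinates $x,y,z$
centred at $\sigma(p)$. Then either $q_2$ has rank at least 2, or, after a linear change,
$q_2=x^2$ and $q_3(0,y,z)=y^3+z^3$.
\item[(R3)] Suppose that $f$ restricts to a square $g^2$ on a line, written as
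$\Lambda=\{x_2=x_3=x_4=0\}$. Then $g\ne0$, and the forms
$\partial f/\partial x_i|_\Lambda$, $i=2,3,4$, span a subspace of dimension at least 2 in
the three-dimensional space of binary quintics modulo $g$.
\item[(R4)] Let $\Sigma\subset X$ be an irreducible surface which $\sigma$ maps
birationally onto its image. Then $\deg\Sigma\ge4$, and $\deg\Sigma\ge8$ if
$\sigma(\Sigma)$ spans $\PP^4$.
\end{itemize}

\begin{proposition}
\label{general}
These conditions hold for all $f$ in a non-empty Zariski open set.
\end{proposition}

\begin{proof}
(R1). A double plane has Du Val singularities unless its branch curve is non-reduced, has
a point of multiplicity at least 4, or has equation in the ideal $(x,y^2)^3$ for some
affine coordinates \cite[II.8 and III.7]{BHPV}. Among plane sextics these loci have
codimension at least $11$, $10-2$ and $12-3$, respectively. Planes in $\PP^4$ depend on
only 6 parameters.

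(R2). A point together with a hyperplane through it depends on 7 parameters. Singularity
imposes 4 conditions, and $\operatorname{rk}q_2\le1$ imposes 3 more. If (R2) fails, then
moreover $q_2=0$ or $q_3(0,y,z)$ has zero discriminant. This gives at least 8 conditions.

(R3). Lines depend on 6 parameters. The vanishing of $f|_\Lambda$ imposes 7 conditions.
Being a square imposes 3, and the vanishing of the $2\times2$ minors of a $3\times3$
matrix imposes 4 further independent conditions.

(R4). Consider irreducible surfaces $\bar\Sigma\subset\PP^4$ of degree $d$, where either
$d\le3$, or $4\le d\le7$ and $\bar\Sigma$ spans $\PP^4$. Divide the corresponding part of
the Chow variety into finitely many irreducible strata $\mathcal T$. By Noetherian
induction we may assume that each stratum is non-singular and admits a simultaneous
resolution, and that the dimensions occurring below are constant on it.

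Let $\psi\colon\tilde\Sigma\to\bar\Sigma$ be the resolution of a general member of
$\mathcal T$, and put $L=\psi^*\OO(1)$. Let $h$ be the Hilbert function of $\bar\Sigma$.
If a surface in $X$ maps birationally onto $\bar\Sigma$, then $\psi^*f$ is the square of
a section of $3L$. For fixed $\bar\Sigma$ such $f$ form a set of codimension at least
$h(6)-h^0(3L)$. So it is enough to prove that
\begin{equation}
\label{count}
\dim\mathcal T+h^0(3L)<h(6).
\end{equation}

Let $N$ be the cokernel of $T_{\tilde\Sigma}\to\psi^*T_{\PP^4}$ modulo torsion. The
characteristic map from the tangent space of $\mathcal T$ to $H^0(N)$ is injective at a
general point. Otherwise there would be a non-zero local vector field on $\mathcal T$
along whose trajectories $\bar\Sigma$ does not move. The sheaf $N(-L)$ is globally
generated of rank 2, so a general section vanishes at only finitely many points. This
section, and the exterior product with it, give an exact sequence
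$0\to\OO(L)\to N\to\OO(K_{\tilde\Sigma}+4L)$. Hence
$$
\dim\mathcal T\le h^0(L)+h^0(K_{\tilde\Sigma}+4L).
$$

Let $C\subset\tilde\Sigma$ be the preimage of a general hyperplane. Let $\gamma$ be its
genus, and put $i=h^0(C,K_C-L)$. We have $\gamma\le d-1$; for $d\ge4$ this is
Castelnuovo's bound. Thus $\deg(K_C-2L)<0$ and $\deg(K_C-L)\le d-4$. So $i=0$ for
$d\le3$, and always $i\le2$ by Clifford's theorem. Restricting repeatedly to $C$ and
applying Riemann--Roch, we find
\begin{align*}
h^0(L)&\le d+2-\gamma+i,\\
h^0(3L)&\le 6d+4-3\gamma+i,\\
h^0(K_{\tilde\Sigma}+4L)&\le 6d-3+4\gamma+i .
\end{align*}
So the left side of \eqref{count} is at most $13d+3+3i$.

On the other hand, $h(6)\ge\sum_{j=0}^6(7-j)h_0(j)$, where $h_0$ is the Hilbert function
of the $d$ points cut on $\bar\Sigma$ by a general plane. Always $h_0(j)\ge\min(d,j+1)$.
If $\bar\Sigma$ spans $\PP^4$, no three of the points are collinear, and
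$h_0(j)\ge\min(d,2j+1)$. We obtain
$$
\begin{array}{c|ccccccc}
d&1&2&3&4&5&6&7\\ \hline
\dim\mathcal T+h^0(3L)\le&16&29&42&61&74&87&100\\
h(6)\ge&28&49&64&85&100&110&120
\end{array}
$$
and \eqref{count} follows.
\end{proof}

From now on $X$ is regular.

\medskip

\noindent{\bf Lines.} Let $\ell\subset X$ be a line. By (R3) the preimage of
$\sigma(\ell)$ is $\ell\cup\ell'$, where $\ell'\ne\ell$ is the image of $\ell$ under the
covering involution. The map $\sigma$ is \'etale along $\ell\setminus\ell'$.

\begin{lemma}
\label{line}
Let $Y$ be any hyperplane section containing $\ell$, and let $\Delta\sim_\QQ H|_Y$ be
effective. Then $\mult_\ell\Delta\le1$.
\end{lemma}

\begin{proof}
Let $S\subset Y$ be a general plane section containing $\ell$. In suitable coordinates it
is given by
$$
w^2=g(x_0,x_1)^2+x_2h(x_0,x_1)+x_2^2(\cdots),
$$
and $\ell=\{x_2=w-g=0\}$. By (R3), $g$ does not divide $h$, so $c=\deg\gcd(g,h)\le2$. The
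normal sheaf $N=\mathcal Hom(I_\ell/I_\ell^2,\OO_\ell)$ of $\ell$ in $S$ is the kernel of
$(2g,-h)\colon\OO(3)\oplus\OO(1)\to\OO(6)$. It has degree $c-2\le0$.

By (R1), $k\ell$ is Cartier on $S$ for some $k>0$. The inclusion
$I_\ell^k\subset\OO_S(-k\ell)$ induces a non-zero map $N^{-k}\to\OO_S(-k\ell)|_\ell$.
Hence $\ell'^2=\ell^2\le\deg N\le0$. Also $\ell\cdot\ell'=1-\ell^2$, since
$\ell+\ell'\sim H|_S$.

Write $\Delta|_S=\alpha\ell+\alpha'\ell'+R$, where $R\ge0$ contains neither line. Degrees
give $\alpha+\alpha'\le2$. If $\alpha>1$, then $\alpha'<\alpha$, and
$$
1=\Delta\cdot\ell'\ge\alpha+(\alpha'-\alpha)\ell^2\ge\alpha,
$$
which is absurd. Thus $\mult_\ell\Delta\le\alpha\le1$.
\end{proof}

\noindent{\bf Singularities of surfaces in $X$.} Let $Z$ be an effective cycle of
dimension 1 or 2. Intersecting with general hyperplane sections through a fibre of
$\sigma$ shows that
\begin{equation}
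\label{fibre}
\sum_{\sigma(p)=\bar p}\mult_pZ\le\deg Z\qquad\text{for every }\bar p\in\PP^4 .
\end{equation}
The next lemma is the usual argument with secant lines; compare \cite{P10}.

\begin{lemma}
\label{secant}
Let $\Sigma\subset X$ be an irreducible surface, and let $C$ be an irreducible curve that
is not a line. Then $\mult_C\Sigma\le\frac12\deg\Sigma$.
\end{lemma}

\begin{proof}
If $\sigma|_C$ has degree 2, apply \eqref{fibre}. Otherwise $\sigma(C)$ is not a line.
Take general $p,p'\in C$, and let $\Lambda$ be the line joining their images. If
$\Lambda\not\subset\sigma(\Sigma)$, a general plane section containing
$\sigma^{-1}(\Lambda)$ meets $\Sigma$ in a finite set, so
$\mult_p\Sigma+\mult_{p'}\Sigma\le\deg\Sigma$. In the remaining case $\sigma(\Sigma)$
contains all secants of $\sigma(C)$. Then $\sigma(C)$ is a plane curve and
$\sigma(\Sigma)$ is its plane. By (R1), $\Sigma$ is a normal surface of degree 2, and
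$\mult_C\Sigma=1$.
\end{proof}

\begin{lemma}
\label{section}
Let $\Sigma\subset X$ be an irreducible surface of degree $d$ that is not a plane section.
Let $p\in\Sigma$, let $Y$ be a general hyperplane section through $p$, and put
$C=\Sigma\cdot Y$. Let $\Pi\cong\PP^2$ be the exceptional divisor of the blow-up of $Y$ at
$p$, and let $C^+$ be the strict transform of $C$.
\begin{itemize}
\item[\rm i)] If $\sigma(\Sigma)$ is not a cone with vertex $\sigma(p)$, then
\begin{equation}
\label{two}
\mult_pC+\mult_qC^+\le d
\end{equation}
for every $q\in\Pi$.
\item[\rm ii)] In all cases, let $\pi\colon(Y,p)\to(\CC^2,0)$ be a general linear
projection in a fixed system of local coordinates. Then $(\CC^2,\frac2d\pi_*C)$ is lc at
$0$.
\end{itemize}
\end{lemma}

\begin{proof}
Note that $Y$ is non-singular at $p$, and view $q$ as a line in $T_pY$. Call $q$
\emph{good} if there is a line $\Lambda\subset\sigma(Y)$ through $\sigma(p)$ such that
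$d\sigma(q)\subset T_{\sigma(p)}\Lambda$ and $\Lambda\not\subset\sigma(\Sigma)$.

Suppose that $q$ is good. A general plane section $S\subset Y$ containing
$\sigma^{-1}(\Lambda)$ contains no component of $C$. The differential of its equation
vanishes on $q$. So its total transform is the sum of $\Pi$ and an effective divisor
through $q$. As $S\cdot C=d$, this gives \eqref{two}.

If $\sigma(\Sigma)$ is not a cone with vertex $\sigma(p)$, it contains only finitely many
lines through $\sigma(p)$, and $\sigma(Y)$ contains none of them. So every $q$ is good,
which proves i).

If $\sigma(\Sigma)$ is such a cone, then its degree $e$ is at least 2 by (R1). We have
\begin{equation}
\label{cone}
C=C_1+\dots+C_e,\qquad\deg C_i=d/e,
\end{equation}
where the cycles $C_i$ lie over distinct lines through $\sigma(p)$. If $q$ is not good,
then $d\sigma(q)$ is non-zero and tangent to one of these lines, say the $i$-th. All
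branches of $C$ tangent to $q$ then belong to $C_i$. By \eqref{fibre},
\begin{equation}
\label{half}
(C^+\cdot\Pi)_q\le\mult_pC_i\le d/2 .
\end{equation}

A general projection keeps distinct tangents of $C$ distinct. It also preserves the
multiplicity of each branch and that of its first strict transform. Indeed, if the
coordinates have orders $k<k'\le k''$ on a branch, these multiplicities are $k$ and
$\min(k,k'-k)$, and suitable coordinates have orders $k,k'$ on its general projection.

Put $\Omega=\frac2d\pi_*C$ and $m=\mult_0\Omega$. By \eqref{fibre}, $m\le2$, and we may
assume that $m>1$. Blow up the origin, with exceptional curve $e_0$. The log pull-back of
$\Omega$ is $\Omega^++(m-1)e_0$. At each point of $e_0$, either this divisor has
multiplicity at most 1 by \eqref{two}, or $\Omega^+$ meets $e_0$ with multiplicity at most
1 by \eqref{half}. In both cases it is lc.
\end{proof}

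\noindent{\bf The fibrations $X_B\to\PP^1$.} The Gauss map of $W$ is finite, so every
hyperplane section $Y$ has isolated singularities and is normal. By (R1) and inversion of
adjunction, $(Y,S)$ is plt for each plane section $S\subset Y$. In particular $Y$ is klt.

For $B=\{x_0=x_1=0\}$ we have
$$
X_B=\{t_0x_0+t_1x_1=0\}\subset X\times\PP^1 .
$$
The fibres of $\rho_B$ are the hyperplane sections $Y_t\supset B$, and the exceptional
divisor $E_B=B\times\PP^1$ is irreducible. If $(p,t)$ is a singular point of $X_B$, then
$p\in B$ and $Y_t$ is singular at $p$. So $p$ is a singular point of $B$, and $\sigma(Y_t)$
is the tangent hyperplane to $W$ at $\sigma(p)$. Thus $X_B$ is a fourfold with isolated
hypersurface singularities, and it is factorial \cite[XI, 3.14]{SGA}. It is terminal,
since $(X_B,F)$ is plt for each fibre $F$. We have
$$
\Pic(X_B)=\ZZ H\oplus\ZZ F,\qquad F=H-E_B,\qquad -K_{X_B}=H+F,
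$$
so $\rho_B$ is a Mori fibre space. If $\M\subset|2nH|$ has multiplicity $\nu$ along $B$,
then its strict transform has class
\begin{equation}
\label{class}
(2n-\nu)H+\nu F=(2n-\nu)(-K_{X_B})+2(\nu-n)F .
\end{equation}

\section{Excluding maximal singularities on $X$.}
\label{sec4}

Let $\M\subset|2nH|$ be mobile, where $2n$ is a positive integer. Throughout this section
we assume that $\mult_B\M\le n$ for every plane section $B$. For general $D_1,D_2\in\M$ put
$$
D=\frac1nD_1\sim_\QQ2H,\qquad Z=\frac1{n^2}D_1\cdot D_2,\qquad\deg Z=8 .
$$
Suppose that $E$ is a maximal singularity of $\frac1n\M$. We obtain a contradiction for
each possible centre.

\medskip

\noindent{\bf The centre is a surface $\Sigma$.} Here $\mult_\Sigma D>1$, so $\Sigma$
occurs in $Z$ with coefficient greater than 1, and $\deg\Sigma\le7$.

Suppose that $\Sigma$ lies in a hyperplane section $Y$. Since $D|_Y$ has degree 4, we get
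$\deg\Sigma\le3$. By (R4), $\sigma|_\Sigma$ has degree 2. So $\sigma(\Sigma)$ is a plane
and $\Sigma$ is a plane section, contrary to our assumption.

Hence $\sigma(\Sigma)$ spans $\PP^4$, and again $\sigma|_\Sigma$ has degree 2 by (R4). The
secants of $\sigma(\Sigma)$ sweep out a set of dimension at least 3. So for a general
secant $\Lambda$, no component of $\sigma^{-1}(\Lambda)$ lies in the base locus of $\M$.
This curve has degree 2 and contains four distinct points of $\Sigma$. Intersecting it
with a general member of $\M$ gives $4n\ge4\mult_\Sigma\M>4n$.

\medskip

\noindent{\bf The centre is a point $p$.} Let $Y$ be a general hyperplane section through
$p$. Choose local coordinates $y_1,\dots,y_4$ with $Y=\{y_1=0\}$, and make a general
linear change of $y_2,y_3,y_4$. Put
$$
\pi=(y_1,y_2,y_3)\colon(X,p)\to(\CC^3,0).
$$
The divisors $D_1,D_2$ are given by Weierstrass polynomials $F_1,F_2$ in $y_4$, and the
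divisor of their resultant is $n^2\pi_*Z$. Let $v=\ord_E$, and take $u$ and $r$ as in lemma
\ref{res}. Put $s=A(u)-1$, so that $a(E)=s+r$.

We claim that every component $\Sigma\ni p$ of $Z$ satisfies
\begin{equation}
\label{comp}
u(\pi_*\Sigma)\le\frac{\deg\Sigma}2\,s .
\end{equation}
Suppose first that $\Sigma$ is not a plane section, and let $d=\deg\Sigma$. The restriction
of $\pi_*\Sigma$ to $\{y_1=0\}$ is $\pi_*(\Sigma\cdot Y)$. By lemma \ref{section} ii) and
inversion of adjunction, $\{y_1=0\}+\frac2d\pi_*\Sigma$ is lc at $0$. Hence
$\frac2du(\pi_*\Sigma)\le A(u)-u(y_1)\le s$.

Now let $\Sigma$ be a plane section. The differential $d\sigma$ has corank at most 1, so
the Zariski tangent space $T_p\Sigma$ has dimension at most 3 and does not contain $T_pY$
for general $Y$. Thus it does not contain the direction of the $y_4$-axis, and $\pi$ embeds
the germ $(\Sigma,p)$. By (R1) the pair $(\CC^3,\pi(\Sigma))$ is plt. The integer
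$A(u)-u(\pi_*\Sigma)$ is therefore positive, which is \eqref{comp}.

Summing \eqref{comp} over the components gives $u(\pi_*Z)\le4s$. By lemma \ref{res},
$$
n^2(s+r)^2<v(F_1)\,v(F_2)\le4n^2sr,
$$
which is impossible.

\medskip

\noindent{\bf The centre is a curve.} By the $4n^2$-inequality, $Z$ has multiplicity
greater than 4 along this curve. By lemma \ref{secant} the curve is a line $\ell$. Put
$\mu=\mult_\ell D>1$. Lemma \ref{line} gives
\begin{equation}
\label{restr}
\mu\le\mult_\ell(D|_Y)\le2
\end{equation}
for each hyperplane section $Y\supset\ell$, the member $D_1$ being chosen not to contain
$Y$. So $\delta=2-\mu$ satisfies $0\le\delta<1$.

Let $X^+\to X$ be the blow-up of $\ell$, with exceptional divisor $G$. The log pull-back
of $D$ is $D^+-\delta G$. In particular $E\ne G$. The centre $\Theta\subset G$ of $E$ on
$X^+$ is thus a curve or a surface dominating $\ell$, and $\mult_\Theta D^+>1$. The
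hyperplane sections through $\ell$ define a map $\eta\colon X^+\dasharrow\PP^2$. For
$p\in\ell\setminus\ell'$, this map is a smooth morphism near the fibre $G_p\cong\PP^2$ of
$G$, and it restricts to an isomorphism $G_p\to\PP^2$. There are three cases:
\begin{itemize}
\item[\it A).] $\Theta$ is a surface and $\eta(\Theta)$ is a curve;
\item[\it B).] $\Theta$ is a surface which dominates $\PP^2$;
\item[\it C).] $\Theta$ is a curve.
\end{itemize}

\noindent{\it The case A).} For general $p$, the divisor $D^+|_{G_p}$ has degree
$\mu\le2$ and contains a copy of $\eta(\Theta)$ with coefficient greater than 1. So
$\eta(\Theta)$ is a line. This means that $\Theta$ lies in the strict transform of a
hyperplane section $Y\supset\ell$. Then
$$
\mult_\ell(D|_Y)\ge\mu+\mult_\Theta D^+>2,
$$
contrary to \eqref{restr}.

\medskip

\noindent{\it The case B).} Let $S$ be a general plane section containing $\ell$. It is
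non-singular away from $\ell\cup\ell'$ by Bertini's theorem. It is non-singular along
$\ell\cup\ell'$ because its plane is not tangent to $W$ at any point of $\sigma(\ell)$. So
$S$ is a K3 surface, on which $\ell^2=\ell'^2=-2$ and $\ell\cdot\ell'=3$. We identify $S$
with its strict transform on $X^+$.

Outside $\ell\cup\ell'$, the base locus of $\M$ meets $S$ in a finite set. Hence
$$
D|_S=\mu\ell+\mu'\ell'+R,\qquad R\sim_\QQ\delta\ell+\delta'\ell',\qquad\delta'=2-\mu',
$$
where $nR$ is a general member of a mobile system. Therefore
\begin{equation}
\label{upper}
R^2=6\delta\delta'-2\delta^2-2\delta'^2
=\frac52\delta^2-2\Bigl(\delta'-\frac32\delta\Bigr)^2\le4\delta .
\end{equation}

The divisor $E$ dominates $\PP^2$, and $S$ is a general fibre of $\eta$. Restricting a
resolution that contains $E$ to this fibre, we obtain an exceptional divisor $e$ over a
point $p\in\ell\setminus\ell'$ of $S$, with negative discrepancy for $(S,R-\delta\ell)$.

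Let $p_1=p,p_2,\dots,p_k$ be the successive point centres of $e$. Let $\nu_i$ be the
multiplicity at $p_i$ of the transform of $R$, and let $r_i$ be the value of $\ord_e$ on the
maximal ideal of $p_i$. Then $r_i\le r_1\le\ord_e\ell$, and negativity of the discrepancy
gives
$$
\sum r_i\nu_i>\sum r_i+\delta r_1 .
$$
So $\sum\max(\nu_i-1,0)>\delta$. Since $\nu^2\ge4(\nu-1)$ for all $\nu$, we get
$R^2\ge\sum\nu_i^2>4\delta$. This contradicts \eqref{upper}.

\medskip

\noindent{\it The case C).} By what has been proved, \emph{every} maximal singularity whose
centre contains $\ell$ has centre $\ell$ on $X$ and has a curve as its centre on $X^+$.

Take a log resolution $\tilde X\to X$ of $\M$ that factors through $X^+$, with exceptional
divisors $E_i$. Let $Y\in|H|$ be general, and put $p=Y\cap\ell$. Then $p$ is a general point
of $\ell$, and $Y$ is general among the hyperplane sections through $p$. The preimage
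$\tilde Y\subset\tilde X$ is a log resolution of the mobile system $\M_Y=\M|_Y$. Its
exceptional divisors are the components of the $E_i\cap\tilde Y$, with the discrepancies
and multiplicities of the $E_i$. Hence, near $p$, the pair $(Y,\frac1n\M_Y)$ fails to be
canonical at $p$ only.

Let $c<1/n$ be the canonical threshold of $\M_Y$ at $p$. Then $(Y,c\M_Y)$ is terminal in a
punctured neighbourhood of $p$. Theorem \ref{kaw} gives coordinates $y_1,y_2,y_3$ with
weights $(1,a,b)$ such that
$$
\wt(\M_Y)>n(a+b).
$$
Every crepant divisor of $(Y,c\M_Y)$ appears on $\tilde Y$. So the divisor of this weighted
blow-up is a component of some $E_i\cap\tilde Y$, where $E_i$ is a maximal singularity with
centre $\ell$. The centre of $E_i$ on $X^+$ is a curve. Consequently the centre of our
divisor on the ordinary blow-up of $p\in Y$ is a point $q$. This forces $a\ge2$, and $q$ is
the direction of the $y_1$-axis.

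Put $C=Z\cdot Y$, and let $S_0$ be the surface germ defined by a general linear combination
of $y_1^2,y_2,y_3$. Its equation has weight 2. The weighted bound for a local intersection
number gives
$$
\mult_pC+\mult_qC^+=(C\cdot S_0)_p\ge\frac{2\wt(\M_Y)^2}{n^2ab}>\frac{2(a+b)^2}{ab}\ge8 .
$$

On the other hand, let $\Sigma\ni p$ be a component of $Z$; it contains $\ell$. If $\Sigma$
is a plane section, then $\Sigma\cdot Y$ is non-singular at $p$, and \eqref{two} holds for
it. Otherwise $\sigma(\Sigma)$ is not a plane, so it is not a cone with vertex at the general
point $\sigma(p)$ of a line. Then \eqref{two} holds by lemma \ref{section} i). Summing over
$\Sigma$ gives $\mult_pC+\mult_qC^+\le8$, a contradiction.

\medskip

All centres are now excluded, and we have the following result.

\begin{proposition}
\label{Xprop}
If $\M\subset|2nH|$ is mobile and $(X,\frac1n\M)$ is not canonical, then $\mult_B\M>n$ for
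some plane section $B$.
\end{proposition}

\section{Excluding maximal singularities over non-singular points of the fibres.}
\label{sec5}

Let $\M_B\subset|m(-K_{X_B})+lF|$ be a mobile system on $X_B$, with $m>0$. We shall show
that $\frac1m\M_B$ has no maximal singularity $E$.

\medskip

\noindent{\bf Horizontal centres.} Suppose that the centre of $E$ dominates $\PP^1$. A
general fibre $Y$ is non-singular, and the restriction of $\M_B$ to it is a mobile subsystem
of $|mH|$ with a maximal singularity. Its self-intersection has degree $2m^2$. By
\eqref{fibre} and the $4n^2$-inequality, the centre on $Y$ is not a point. So it is a curve,
of multiplicity greater than $m$ and hence of degree 1. This contradicts lemma \ref{line}.

\medskip

\noindent{\bf Centres in a fibre.} Suppose that the centre lies in a fibre $Y$, and let $mD$
be a general member of $\M_B$. Since $\ord_EY\ge1$, the pair $(X_B,Y+D)$ is not lc. By
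inversion of adjunction, neither is $(Y,D|_Y)$. So it suffices to prove:
\begin{itemize}
\item[$(*)$] \emph{for every hyperplane section $Y$ and every effective
$\Delta\sim_\QQ H|_Y$, the pair $(Y,\Delta)$ is lc.}
\end{itemize}
This use of thresholds of fibres follows \cite{Ch1} and \cite{P21}. For a general
non-singular sextic double solid the assertion is known \cite{P05,CPW}, but we need it for
all members of $|H|$.

The pair $(Y,S)$ is lc for each plane section $S\subset Y$. We can write $\Delta$ as a convex
combination of plane sections and of an effective divisor $\QQ$-linearly equivalent to $H|_Y$
that contains no plane section. So we assume from now on that \emph{no component of $\Delta$
is a plane section}.

Fix $p\in Y$. Let $Y'$ be a general hyperplane section through $p$, and put $S=Y\cap Y'$. By
inversion of adjunction, $(Y,\Delta)$ is lc at $p$ if $(S,\Delta|_S)$ is. The surface $S$ is
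$\QQ$-factorial and $\deg\Delta=2$. By convexity, it is therefore enough to show the following
for each component $\Sigma\ni p$ of $\Delta$, with $d=\deg\Sigma$:
\begin{equation}
\label{goal}
(S,\Omega)\text{ is lc at }p,\qquad\text{where }\Omega=\frac2dC,\quad C=\Sigma\cdot Y' .
\end{equation}

Suppose that $Y$ is non-singular at $p$. Then $\sigma(Y)$ is not tangent to $W$ at
$\sigma(p)$, and neither is the general plane $\sigma(S)$. So $S$ is non-singular at $p$, and
a general projection $(Y',p)\to(\CC^2,0)$ maps the germ of $S$ isomorphically onto
$(\CC^2,0)$. Thus \eqref{goal} is lemma \ref{section} ii), applied to $Y'$. We have proved:

\begin{proposition}
\label{smoothprop}
Assertion $(*)$ holds at all non-singular points of $Y$.
\end{proposition}

\section{Excluding maximal singularities over singular points of the fibres.}
\label{sec6}

We keep the notation and the assumption on $\Delta$, and let $p$ be a singular point of $Y$.
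Write $Y$ as $w^2=q_2+q_3+\dots$. By (R2), either $q_2$ has rank at least 2 (case A), or it
has rank 1 (case B).

\medskip

\noindent{\bf The case A: $q_2$ has rank at least 2.} Here $p$ is an ordinary double point of
$S$. Blow it up, and let $Q\subset S^+$ be the exceptional $(-2)$-curve. Projection from
$\sigma(p)$ defines a morphism $S^+\to\PP^1$ whose fibres have class $H-Q$. Write the
pull-back of $\Omega$ as $\Omega^++\kappa Q$. Then
$$
\Omega^+\cdot Q=2\kappa,\qquad\Omega^+\cdot(H-Q)=2-2\kappa\ge0 .
$$
The blow-up is crepant, so we must check that $\Omega^++\kappa Q$ is lc at each $q\in Q$.

Suppose that $\sigma(\Sigma)$ is not a cone with vertex $\sigma(p)$. Then no component of $C$
lies over a line through $\sigma(p)$, so no component of $\Omega^+$ lies in a fibre.
Intersecting with the fibre through $q$ gives $\mult_q\Omega^+\le2-2\kappa$, and lemma
\ref{surf} applies.

If $\sigma(\Sigma)$ is such a cone, use the decomposition \eqref{cone}. The cycles $C_i^+$ lie
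in distinct fibres, and $C_i^+\cdot Q=C_i^+\cdot H=d/e$. Hence
$(\Omega^+\cdot Q)_q\le2/e\le1$, and inversion of adjunction applies. This proves
\eqref{goal}.

\medskip

\noindent{\bf The case B: $q_2$ has rank 1.} Here we work on $Y$ directly. Take coordinates
as in (R2), put $s=w-x$ and $t=w+x$, and give $(s,t,y,z)$ the weights $(3,3,2,2)$. The
equation of $Y$ in $\CC^4$ is
$$
\Phi=\Phi_0+(\text{terms of weight}\ge7),\qquad\Phi_0=st-y^3-z^3 .
$$

Choose $k>0$ such that $k\Delta$ is Cartier, and let $h\in\CC\{s,t,y,z\}$ restrict to a local
equation of $k\Delta$. The plane section $\{x=0\}$ is not a component of $\Delta$. So for
general $\lambda$, the irreducible curve $\Gamma=\{x=0,\ z=\lambda y\}\subset Y$ is not
contained in $\Delta$. This curve has degree 2 and has a cusp at $p$. On its branch at $p$
the coordinates $s,t,y,z$ have orders $3,3,2,2$. Therefore
\begin{equation}
\label{weight}
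\wt(h)\le k\Delta\cdot\Gamma=2k .
\end{equation}

Choose $h$ with the largest possible weight. Then its initial form $h_0$ is not divisible by
$\Phi_0$. After subtracting a multiple of $\Phi$ from $h$, we may assume that no monomial of
$h_0$ is divisible by $st$. By adjunction it is enough to prove that
\begin{equation}
\label{ambient}
\Bigl(\CC^4,\ \{\Phi=0\}+\frac1k\{h=0\}\Bigr)
\end{equation}
is lc at the origin.

By semicontinuity we may replace $(\Phi,h)$ with $(\Phi_0,h_0)$. We degenerate once more,
using the action $(s,t)\mapsto(\lambda s,\lambda^{-1}t)$, which fixes $\Phi_0$. Up to
exchanging $s$ and $t$, this reduces us to
$$
h=s^jL_1\cdots L_i,
$$
where the $L$'s are linear forms in $y,z$, and $3j+2i\le2k$ by \eqref{weight}. Then
$\frac1k\{h=0\}$ is a combination of the divisors $\frac23\{s=0\}$ and $\{L=0\}$, with
non-negative coefficients whose sum is $(3j+2i)/2k\le1$. By convexity only two pairs remain
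to be checked.

The restriction of $\{\Phi_0=0\}$ to $\{L=0\}\cong\CC^3$ is an $A_2$ singularity or a pair of
transversal planes. So $\{\Phi_0=0\}+\{L=0\}$ is lc by inversion of adjunction.

The exponents of the three monomials of $\Phi_0$ are linearly independent, so $\Phi_0$ is
non-degenerate for every face of its Newton polyhedron. Hence $\{\Phi_0=0\}+\frac23\{s=0\}$
has a toric log resolution. The toric divisor with weights
$(\alpha_s,\alpha_t,\alpha_y,\alpha_z)$ has log discrepancy
$$
\frac13\alpha_s+\alpha_t+\alpha_y+\alpha_z-\min(\alpha_s+\alpha_t,\,3\alpha_y,\,3\alpha_z).
$$
Bounding the minimum by the mean, we see that this is at least $\frac23\alpha_t\ge0$. So
\eqref{ambient} is lc.

\medskip

Together with proposition \ref{smoothprop}, the two cases establish $(*)$. By section
\ref{sec5} we obtain:

\begin{proposition}
\label{XBprop}
For every plane section $B$ and every mobile system $\M_B\subset|m(-K_{X_B})+lF|$ with $m>0$,
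the pair $(X_B,\frac1m\M_B)$ is canonical.
\end{proposition}

\section{Conclusion.}
\label{sec7}

Let $\rho'\colon V\to T$ and $\chi$ be as in theorem \ref{main}. Choose a very ample system
$\M'=|m'(-K_V)+\rho'^*L'|$, with $m'>0$ and $L'$ ample on $T$. Let $\M\subset|2nH|$ be its
strict transform on $X$. We define a Mori fibre space $\rho\colon U\to T_0$ and a number $m$
as follows.

If $(X,\frac1n\M)$ is canonical, take $U=X$, with $T_0$ a point, and $m=n$. Otherwise
proposition \ref{Xprop} gives a plane section $B$ with $\nu=\mult_B\M>n$. Take $U=X_B$,
$T_0=\PP^1$ and $m=2n-\nu$. Here $m>0$ by \eqref{class}, since $\M$ defines a birational map.

In both cases the transform $\M_U$ has the ample class $m(-K_U)+\rho^*L$, with $L$ ample on
$T_0$, and $(U,\frac1m\M_U)$ is canonical. For $U=X_B$ this follows from \eqref{class} and
proposition \ref{XBprop}.

We finish with the Noether--Fano argument of \cite[Theorem 4.2]{Co}, which we recall since it
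is stated there for threefolds. Take a common resolution $\alpha\colon\tilde U\to U$,
$\beta\colon\tilde U\to V$, and a general $N\in\beta^*\M'$. Then
$$
K_{\tilde U}+\frac1mN\sim_\QQ\frac1m\alpha^*\rho^*L+E_\alpha,\qquad
K_{\tilde U}+\frac1{m'}N\sim_\QQ\frac1{m'}\beta^*\rho'^*L'+E_\beta .
$$
Here $E_\alpha\ge0$ is $\alpha$-exceptional, and $E_\beta\ge0$ is supported on exactly the
$\beta$-exceptional divisors. Pushing the first relation to $V$ and restricting to a general
fibre gives $m\le m'$. Pushing the second to $U$ gives $m'\le m$ in the same way.

The negativity lemma, applied to $\alpha$ and to $\beta$, now yields $E_\alpha=E_\beta$. So
$\alpha^*\rho^*L\sim_\QQ\beta^*\rho'^*L'$, which identifies $T_0$ with $T$ compatibly with the
fibrations. Thus $U$ and $V$ have the same Picard number. Since every $\beta$-exceptional
divisor is $\alpha$-exceptional, $U\dasharrow V$ is an isomorphism in codimension 1. It takes
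an ample class to an ample class, so it is an isomorphism. This proves the main assertion of
theorem \ref{main}.

For i), take $V=X$. The second alternative is impossible because $X_B$ has Picard number 2.
The group $\Aut(X)$ is an extension of the group of linear automorphisms of $W$ by the
covering involution, and a general $W$ has no non-trivial linear automorphisms \cite{MM}.

For ii), resolve the given map $X\dasharrow T'$ and run the minimal model program over $T'$.
The general fibre is uniruled, so by \cite[Corollary 1.3.3]{BCHM} we arrive at a Mori fibre
space $V\to T$ over $T'$. As $\dim T\ge\dim T'>0$, it is one of the fibrations $\rho_B$. The
morphism $\PP^1=T\to T'$ is dominant with connected general fibre, so it is birational.
Finally, iii) is a special case of ii). The proof of theorem \ref{main} is complete.

Two fibrations $\rho_B$ and $\rho_{B'}$ are birational over the base exactly when an
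automorphism of $X$ takes $B$ to $B'$, by i). So for general $f$, the Mori structures on $X$
other than $X$ itself correspond bijectively to the planes in $\PP^4$.

\end{document}
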